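\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{cmain}[main]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{constr}[theorem]{Construction}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\CAT}{\mathrm{CAT}(0)}

\begin{document}

\title[Tits Alternative for arbitrary actions]{Tits Alternative for arbitrary actions on $2$-dimensional $\CAT$ complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a group acting on a $2$-dimensional $\CAT$ complex either contains a nonabelian free group acting freely, or is (locally elliptic)-by-(virtually abelian of rank at most $2$). Nothing is assumed about the cell stabilisers or the number of generators.
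\end{abstract}

\maketitle

\section{Introduction}

We work with two classes of simplicial complexes of dimension $\leq 2$. In a \emph{triangle complex} the simplices carry smooth Riemannian metrics that agree on common faces, and each vertex lies in only finitely many isometry types of simplices. Such a complex is $\CAT$ if its length metric is complete and $\CAT$. This includes the complexes of \cite{OP}, where finiteness is required in each metric ball. In a \emph{Euclidean complex} the simplices are Euclidean, with no restriction on their shapes. It is \emph{nonpositively curved} if each cycle in each vertex link has length $\geq 2\pi$.

Groups act, not necessarily faithfully, by simplicial automorphisms that are isometric on simplices. An element or a subgroup is \emph{elliptic} if it fixes a point. A subgroup is \emph{locally elliptic} if its finitely generated subgroups are elliptic.

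\begin{main}
\label{thm:main}
Let $G$ be a group acting on $X$, which is either a $\CAT$ triangle complex or a simply connected nonpositively curved Euclidean complex. Then exactly one of the following holds.
\begin{enumerate}[(i)]
\item $G$ contains a nonabelian free group acting freely on $X$.
\item $G$ has a locally elliptic normal subgroup $N$ such that a subgroup of index $\leq 12$ in $G/N$ embeds in $\Q^2$.
\end{enumerate}
In case (ii) one can choose $N$ so that the elliptic elements of $G$ are exactly the ones of finite order in $G/N$, and so that $G/N$ is crystallographic of dimension $\leq 2$ if $G$ is finitely generated.
\end{main}

Osajda and Przytycki \cite[Thm~A]{OP} treated finitely generated groups acting with a bound on the order of the cell stabilisers. Their theorem is the last assertion of the following.

\begin{cmain}
\label{cor:proper}
Let $G$ and $X$ be as in Theorem~\ref{thm:main}, and suppose that $G$ contains no nonabelian free group. If the cell stabilisers are finite, then $G$ is (locally finite)-by-(virtually abelian). If they have bounded order, then $G$ is virtually abelian. If in addition $G$ is finitely generated, then it is virtually cyclic or virtually $\Z^2$.
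\end{cmain}

For infinite stabilisers we obtain a combination theorem.

\begin{cmain}
\label{cor:comb}
Let $G$ and $X$ be as in Theorem~\ref{thm:main}. Let $\mathcal S$ be the family of those finitely generated subgroups of cell stabilisers that contain no nonabelian free group.
\begin{enumerate}[(i)]
\item If all groups in $\mathcal S$ are amenable, then each subgroup of $G$ is amenable or contains a nonabelian free group.
\item If for some $d$ each group in $\mathcal S$ has a solvable subgroup of index and derived length $\leq d$, then each subgroup of $G$ is virtually solvable or contains a nonabelian free group.
\end{enumerate}
\end{cmain}

The bound $d$ is needed, and so is $N$ in Theorem~\ref{thm:main}, because $A_5\wr\Z$ acts on a $\CAT$ square complex with finite stabilisers (see \cite[\S1]{OP0}).

Part (ii) applies to the fundamental group of any finite nonpositively curved $2$-dimensional complex of groups whose local groups are hyperbolic, or linear in characteristic $0$. It also gives a common proof of two theorems that were obtained by separate methods. One is the Tits Alternative for $2$-dimensional Artin groups, due to Martin \cite{M}. Here one uses the modified Deligne complex \cite{CD}, whose stabilisers are cyclic or dihedral Artin groups. The other is the Tits Alternative for $\mathrm{Tame}(\mathbf k^3)$ in characteristic $0$, due to Lamy and Przytycki \cite{LP}. The hypothesis on the stabilisers is checked in \cite[\S3.2]{LP}.

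Here is the geometric form of the alternative.

\begin{cmain}
\label{cor:geom}
Let $G$ be a group acting on a $\CAT$ triangle complex $X$.
\begin{enumerate}[(i)]
\item If $G$ has no finite orbit in $X\cup\partial_\infty X$, then it contains a nonabelian free group acting freely on $X$.
\item If $G$ is finitely generated and all its elements are elliptic, then $G$ is elliptic.
\end{enumerate}
\end{cmain}

The first case of Theorem~\ref{thm:main} is reduced to the second by the following.

\begin{main}
\label{thm:model}
Let $G$ be a group acting on a $\CAT$ triangle complex $X$. Then some $G$-invariant subdivision of $X$ has a $G$-invariant structure of a nonpositively curved Euclidean complex.
\end{main}

\subsection*{Motivation and relation to other results}
Tits \cite{T} showed that a finitely generated linear group without nonabelian free subgroups is virtually solvable. The same is expected of subgroups of groups acting properly and cocompactly on $\CAT$ spaces. For $2$-dimensional complexes, Ballmann and Brin \cite{BB} proved it for the cocompact group itself, and Osajda and Przytycki \cite{OP0,OP} for its subgroups. We do not address higher dimensions.

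For actions with arbitrary stabilisers, an alternative of the shape of Theorem~\ref{thm:main} is known for finite-dimensional $\CAT$ cube complexes, by the work of Caprace and Sageev \cite{CS} (see \cite[Thm~2.10]{G}). Martin and Przytycki \cite{MP} derived from it combination theorems like Corollary~\ref{cor:comb}. Le Bars, L\'ecureux and Schillewaert \cite{LLS} studied non-elementary actions on buildings of type $\widetilde A_2$, including nondiscrete ones, and obtained a Tits Alternative for them. For general $2$-dimensional complexes, the results known to us produce a single non-elliptic element. Norin, Osajda and Przytycki \cite[Thm~1.1]{NOP} proved Corollary~\ref{cor:geom}(ii) assuming that the elliptic elements have finite order, or $X$ is locally finite, or $X$ has rational angles. There are recent fixed point theorems in all finite dimensions, for groups of bounded exponent \cite{HIJKW} and for actions with a uniform elliptic gap \cite{S}.

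We borrow from \cite{OP0} the exhaustion of $X$ by cocompact subcomplexes, and from \cite{BB} the use of recurrence with respect to the Liouville measure. Our tilted geodesics are a variant of the sheared geodesics of \cite{OP}. However, both halves of the argument in \cite{OP0,OP} depend on the bound on the stabilisers. When the cocompact subcomplexes collapse to graphs, that bound is used to show that a sequence of groups stabilises. We pass instead to a limit of trees. When some cocompact subcomplex without free edges branches, it is shown there that $G$ has a free subgroup. This is false in general: the solvable group $BS(1,2)\times BS(1,2)$ acts cocompactly on a product of two trivalent trees. We determine which kind of branching forces a free subgroup, and show that otherwise $X/N$ is essentially a surface.

\subsection*{Organisation}
Theorem~\ref{thm:model} is proved in Section~\ref{sec:model}. In Section~\ref{sec:cs} we deduce Theorem~\ref{thm:main} and its corollaries from Propositions~\ref{prop:tree} and~\ref{prop:sheet}. The first of these is proved in Section~\ref{sec:tree}. Section~\ref{sec:tilt} contains a ping-pong criterion, and Section~\ref{sec:circ} a recurrence lemma. We combine them in Section~\ref{sec:free} to find free subgroups. In Section~\ref{sec:branched} we analyse the remaining complexes and prove Proposition~\ref{prop:sheet}.

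\section{Euclidean models}
\label{sec:model}

We use the classical device of replacing triangles by comparison triangles.

\begin{proof}[Proof of Theorem~\ref{thm:model}]
By \cite[Lem~2.1]{NOP}, after subdividing we can assume that the stabiliser of each simplex fixes it pointwise. We make all choices for orbit representatives, and translate them.

Fix a model for each isometry type of triangle, and cut it into $n^2$ small triangles by affine lines parallel to the sides. For large $n$, the rescaled metric on each small triangle $\tau$ is $C^\infty$-close to a constant one. So we can fix $n$ such that each $\tau$ is swept out by geodesics from its barycentre $c_\tau$, which are disjoint away from $c_\tau$ and meet $\partial\tau$ only at their endpoints. Transfer these subdivisions to $X$. Each edge of $X$ lies in finitely many types of triangles, so it receives finitely many subdivision points. Add finitely many further points to each of the resulting edges, so that each $\partial\tau$ is divided into arcs of length $<d(c_\tau,\partial\tau)$. Join $c_\tau$ to all the subdivision points of $\partial \tau$ by the above geodesics, which we call \emph{spokes}. They are local geodesics, hence geodesics, in $X$. We obtain a subdivision $X'$.

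Give each edge of $X'$ the length equal to the distance in $X$ between its endpoints. In a triangle $c_\tau yz$ of $X'$ no vertex lies on the geodesic between the other two, since the spokes meet $\partial \tau$ only at their endpoints and $d(y,z)<d(y,c_\tau)$. Thus the triangle inequalities are strict, and $X'$ becomes a Euclidean complex.

Consider a cycle in the link of a vertex $v$ of $X'$, and let $\beta$ be the loop in $X$ formed by the corresponding sides opposite to $v$. Since $X$ is contractible, the map $H_2(X,X\setminus v)\to H_1(X\setminus v)$ is an isomorphism. The first group is the first homology group of the link, so $\beta$ is not null-homotopic in $X\setminus v$. Let $\beta'$ be the geodesic polygon with the same vertices $y_0,\ldots,y_m=y_0$ as $\beta$. Then $\beta'=\beta$, unless $v$ is one of the $c_\tau$. In that case each side of $\beta$ lies in a ball missing $v$. Balls are convex, so $\beta'$ is homotopic to $\beta$ in $X\setminus v$.

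For $x$ on the geodesic $y_iy_{i+1}$, Alexandrov's lemma \cite[I.2.16]{BH} shows that $\angle_v(y_i,x)+\angle_v(x,y_{i+1})$ is at most the comparison angle at $v$ between $y_i$ and $y_{i+1}$. Suppose that these comparison angles sum to less than $2\pi$. Then, going around $\beta'$ in one of the two directions, we get $\angle_v(y_0,x)<\pi$ for each $x\in\beta'$. Thus the geodesics $y_0x$ miss $v$ and contract $\beta'$ in $X\setminus v$, which is a contradiction.
\end{proof}

The conclusion of Theorem~\ref{thm:main} depends only on which subgroups are elliptic. So, until further notice, \emph{$X$ is a simply connected nonpositively curved Euclidean complex}. After a barycentric subdivision, \emph{$G$ preserves a colouring of the vertices with three colours in which adjacent vertices have distinct colours}. Then each elliptic subgroup fixes a vertex, and each simplex embeds in $X/G$. Two triangles containing a simplex $\sigma$ are in the same $G$-orbit if and only if they are in the same $\Stab(\sigma)$-orbit.

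We use the metric on $X$ only through the following.

\begin{rem}
\label{rem:cat}
If $Z\subset X$ is a connected subcomplex with finitely many isometry types of simplices, then its universal cover is a complete $\CAT$ space \cite[I.7.19, II.4.1, II.5.2, II.5.6]{BH}. In this space the Alexandrov angle at a vertex is the minimum of $\pi$ and the distance in the link.
\end{rem}

\section{$G$-cocompact subcomplexes}
\label{sec:cs}

Following \cite{OP0}, a \emph{$G$-c.s.}\ is a $G$-invariant subcomplex with finitely many orbits of simplices. A subcomplex is \emph{essential} if it is a nonempty union of triangles and each of its edges lies in at least two of its triangles. A \emph{gallery} is a sequence of triangles in which consecutive ones share an edge.

We call $G$ \emph{small} if it has no nonabelian free subgroup acting freely. We say that $G$ has \emph{rank $n$} if it has a locally elliptic normal subgroup $N(G)$ such that $G/N(G)$ is an $n$-dimensional crystallographic group, and the elliptic elements of $G$ are exactly the ones of finite order in $G/N(G)$. For $n=0$ this quotient is trivial, and for $n=1$ it is $\Z$ or $D_\infty$.

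Theorem~\ref{thm:main} rests on the following two statements.

\begin{prop}
\label{prop:tree}
Suppose that $G$ is finitely generated and small, and that $X$ contains no essential $G$-c.s. Then $G$ has rank $0$ or $1$.
\end{prop}

\begin{prop}
\label{prop:sheet}
Suppose that $G$ is small, and that $X$ has connected vertex links and is a union of essential $G$-c.s. Then $G$ has rank $1$ or $2$.
\end{prop}

\begin{constr}
\label{con:exhaust}
Let $G$ be finitely generated. Then there is a connected $G$-c.s.\ $Z_1$ containing any given finite set of vertices. There are countably many edge-loops in a $G$-c.s., and countably many elements in $G$. So we can find connected $G$-c.s.\ $Z_1\subset Z_2\subset\cdots$ whose union is simply connected and contains a fixed vertex of each elliptic element. To determine the rank of $G$, we can replace $X$ by this union.

Let $\widetilde Z_k$ be the universal cover of $Z_k$, and let $G_k$ be the group of pairs consisting of an element of $G$ and its lift to $\widetilde Z_k$. A choice of basepoints gives maps $\widetilde Z_k\to\widetilde Z_{k+1}$ and $G_k\to G_{k+1}$. For each $g\in G$ choose lifts $g_k\in G_k$ compatible with these maps. Similarly, choose compatible lifts $\sigma_k$ of each simplex $\sigma$, for large $k$. Each loop in $Z_k$ dies in some $Z_l$. Thus \emph{any given relation of the form $gh=f$, $g\sigma=\sigma'$ or $\sigma\subset\sigma'$ holds among the chosen lifts for all large $k$}. In particular, $g$ is elliptic if and only if $g_k$ fixes a vertex for all large $k$.
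\end{constr}

\begin{lemma}
\label{lem:finite}
A finitely generated group $G$ with an elliptic subgroup of finite index is elliptic. Consequently, an arbitrary $G$ has rank $n$ provided that it has a locally elliptic normal subgroup $N$ such that $G/N$ is virtually $\Z^n$ and elliptic elements have finite order in $G/N$.
\end{lemma}

\begin{proof}
Take $Z_1$ to contain a finite orbit of vertices. For large $k$ the lifts of the generators permute the chosen lifts of these vertices. By Remark~\ref{rem:cat} they have a common fixed point in $\widetilde Z_k$, which projects to a fixed point of $G$. For the second assertion, let $N(G)$ be the preimage of the maximal finite normal subgroup of $G/N$. Then $G/N(G)$ is crystallographic, and the remaining conditions follow from the first assertion.
\end{proof}

\begin{constr}
\label{con:tree}
We continue Construction~\ref{con:exhaust}. If an edge lies in exactly one triangle of $Z_k$, remove the $G$-orbits of the interiors of both. Thanks to the colouring, this is an equivariant deformation retraction. After finitely many such steps we reach a subcomplex $Z_k'$, containing all the vertices of $Z_k$. The union $C_k$ of its triangles is the largest essential subcomplex of $Z_k$, or is empty if there is none.

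The preimage $\widetilde Z_k'\subset\widetilde Z_k$ of $Z_k'$ is simply connected. Its \emph{pieces} are the closures of the components of the complement of its vertex set. Let $\Lambda_k$ be the bipartite incidence graph of the pieces and the vertices of $\widetilde Z'_k$. To \emph{split} a vertex means to replace it by one copy for each component of its link. Splitting each vertex and joining its copies by edges to a new point does not change the homotopy type. It follows that $\Lambda_k$ is a tree, and that the pieces are simply connected and have connected links. The group $G_k$ acts on $\Lambda_k$.

A \emph{sheet} is a component of the complex obtained from $\bigcup_k C_k$ by splitting all its vertices. It is a nonpositively curved Euclidean complex with connected links.
\end{constr}

\begin{lemma}
\label{lem:sheet}
Let $W$ be a sheet, with stabiliser $H<G$.
\begin{enumerate}[(i)]
\item $W$ is simply connected and is a union of essential $H$-c.s.
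\item An element of $H$ is elliptic on $W$ if and only if it is elliptic on $X$.
\item If $G$ is small and some $h\in H$ is not elliptic, then $H=G$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $k$, let $W_k$ be the piece containing the chosen lift of a fixed triangle of $W$. It has a natural map to $W$. Any given gallery in $W$ lifts into $W_k$ for large $k$, to a closed gallery if it was closed. In particular, for each $g\in G$ we have $g_kW_k=(gW)_k$ for large $k$.

(i) A loop in $W$ can be pushed off the vertices, and then it lifts to a loop in some $W_k$, where it is contractible. For large $k$ the triangles of $C_k$ lying in $W$ form an essential $H$-c.s., and these exhaust $W$.

(ii) If $h\in H$ fixes a vertex $v$ of $X$, then for large $k$ the lift $h_k$ fixes both $v_k$ and $W_k$ in $\Lambda_k$. So it fixes a neighbour of $W_k$ in $\Lambda_k$, that is, a vertex of the piece $W_k$. Thus $h$ is elliptic on $W$. The converse is clear.

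(iii) Suppose $gW\neq W$. By Lemma~\ref{lem:finite}, no nontrivial power of $h$ is elliptic. So for large $k$ the group $\langle h_k\rangle$ acts freely on the edges of $\Lambda_k$ at $W_k$. Likewise, $\langle g_kh_kg_k^{-1}\rangle$ acts freely on the edges at $g_kW_k\neq W_k$. By ping-pong they generate their free product, and its elements not conjugate into a factor are hyperbolic on $\Lambda_k$. Hence $h$ and $ghg^{-1}$ generate a nonabelian free group acting freely on $X$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The two cases exclude each other, since a subgroup acting freely embeds in $G/N$. Suppose that $G$ is small.

Assume first that $G$ is finitely generated, and perform Constructions~\ref{con:exhaust} and~\ref{con:tree}. If there are no sheets, then $G$ has rank $\leq 1$ by Proposition~\ref{prop:tree}. Otherwise, by Lemma~\ref{lem:sheet}(i,ii), Proposition~\ref{prop:sheet} applies to the action of $H$ on a sheet $W$. So $H$ has rank $1$ or $2$, both on $W$ and on $X$. By Lemma~\ref{lem:sheet}(iii) we have $H=G$.

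Now let $G$ be arbitrary, and let $F<F'$ be finitely generated subgroups. Crystallographic groups have no nontrivial normal torsion subgroups. Hence $F\cap N(F')\subset N(F)$, and $F/N(F)$ is the quotient of the image $\Gamma$ of $F$ in $F'/N(F')$ by a finite normal subgroup. So the rank of $F$ is at most that of $F'$. If the ranks are equal, then $\Gamma$ has finite index and is itself crystallographic, which gives $N(F)=F\cap N(F')$.

Let $n\leq 2$ be the maximal rank, and let $N$ be the union of the $N(F)$ over all finitely generated $F$ of rank $n$. Then $N$ is normal and locally elliptic, and $G/N$ is a directed union of $n$-dimensional crystallographic groups. Their translation subgroups have index $\leq 12$. So the union of these subgroups has index $\leq 12$ in $G/N$, and it is torsion-free abelian of rank $n$. The elliptic elements are as required, since this holds in each $F$.
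\end{proof}

In the next three proofs, $X$ is again as in the introduction, and $N$ is given by Theorem~\ref{thm:main}(ii).

\begin{proof}[Proof of Corollary~\ref{cor:proper}]
Each finitely generated subgroup of $N$ stabilises a cell. So $N$ is locally finite, and it is finite if there is a bound on the order of the stabilisers. In the latter case a finite index subgroup $G'$ centralises $N$ and has image $A<\Q^2$ in $G/N$. The commutators in $G'$ are central and lie in $N$, so for $m=|N|$ the $m$-th powers are central in $G'$. Since $A/mA$ is finite, the centre of $G'$ has finite index. If $G$ is finitely generated, then it is thus virtually $\Z^n$ with $n\leq 2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:comb}]
The hypotheses pass to subgroups, so we can assume that $G$ itself contains no nonabelian free group. Then the finitely generated subgroups of $N$ belong to $\mathcal S$, which proves (i). In (ii), each of them has a finite nonempty set of solvable subgroups of index and derived length $\leq d$. These sets form an inverse system under intersection, and a point of the inverse limit gives a solvable subgroup of finite index in $N$. Being virtually solvable is preserved under extensions.
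\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:geom}]
In (ii), the crystallographic group $G/N$ is torsion, hence trivial. For (i), suppose that $G$ is small. If $N$ is not elliptic, then the fixed point sets of its finitely generated subgroups form a $G$-invariant filtering family of closed convex sets with empty intersection. Since $X$ is finite-dimensional, their boundaries intersect in a nonempty set of radius $\leq\frac\pi2$ \cite[Thm~1.1]{CL}. Its canonical circumcentre \cite{BL} is fixed by $G$. If $N$ is elliptic, then an abelian finite index subgroup of $G/N$ acts on the fixed point set of $N$. Being amenable, it fixes a point at infinity or preserves a flat \cite[Thm~1.6]{CL}. An abelian group of isometries of a Euclidean space fixes a point of that space or of its boundary. In all cases $G$ has a finite orbit in $X\cup\partial_\infty X$.
\end{proof}

\section{No essential subcomplexes}
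\label{sec:tree}

For an isometry $s$ of a tree, let $\ell(s)$ be its translation length and let $A_s$ be its axis or fixed point set. We recall the following from \cite[\S1 and Lem~2.6]{CM}.
\begin{enumerate}[(a)]
\item We have $d(x,sx)=\ell(s)+2d(x,A_s)$.
\item If $d(A_s,A_t)>0$, then $\ell(st)=\ell(s)+\ell(t)+2d(A_s,A_t)$.
\item If $s,t$ are hyperbolic and $A_s\cap A_t$ is empty or has length less than both $\ell(s)$ and $\ell(t)$, then $s,t$ generate a free group of rank $2$ acting freely.
\end{enumerate}
The rescaling argument below is a standard one, going back to \cite{CM} and to the work of Bestvina and Paulin.

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
In Construction~\ref{con:tree}, each $Z'_k$ is now a graph and $\Lambda_k$ is the barycentric subdivision of $\widetilde Z_k'$. A subgroup of $G_k$ fixing a point of $\Lambda_k$ fixes a vertex of $\widetilde Z_k$.

Let $S$ be a finite generating set of $G$. Let $\lambda_k$ be the maximum of $\ell(s_k)$ and $\ell(s_kt_k)$ over $s,t\in S$. By (a) and (b), the subtrees $\{x\colon d(x,s_kx)\leq\lambda_k\}$ pairwise intersect, so they have a common point. If some $\lambda_k$ is $0$, then $G$ is elliptic and has rank $0$. Otherwise, fix a nonprincipal ultrafilter on the set of $k$, and let $g\in S\cup S^2$ satisfy $\ell(g_k)=\lambda_k$ for almost all $k$. By (a), the axis $A_k$ of $g_k$ contains a point $x_k$ moved at most $2\lambda_k$ by each $s_k$. Thus $G$ acts on the $\R$-tree that is the ultralimit of the $(\Lambda_k,x_k)$ rescaled by $\lambda_k^{-1}$. The element $g$ is hyperbolic, with axis $A=\lim A_k$.

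We claim that for each $f\in G$ the lines $A$ and $fA$ share an end. The set $A_k\cap f_kA_k$, if nonempty, is at distance $O(\lambda_k)$ from $x_k$. So if the claim fails, then for some $n$ this set has length $<n\lambda_k$ for almost all $k$. By (c), the elements $g^n$ and $fg^nf^{-1}$ then generate a nonabelian free group acting freely on $X$. This contradiction justifies the claim.

A family of pairwise intersecting $2$-element sets has a common element or consists of three subsets of a $3$-element set. No power $g^n\neq 1$ fixes three ends. Hence all the translates of $A$ have a common end, and a subgroup $G^+$ of index $\leq 2$ fixes an end of $A$. Parametrise $A_k$ by arc length, towards that end, with $A_k(0)=x_k$.

Each $f\in G^+$ translates a subray of $A$ within $A$. In a tree, a segment with endpoints $\varepsilon$-close to a line lies in that line, except for at most $\varepsilon$ at either end. Thus there are numbers $R_f$ and $\chi_k(f)=O(\lambda_k)$ such that, for each $R>R_f$ and almost all $k$,
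\[
f_kA_k(t)=A_k\big(t+\chi_k(f)\big)\quad\text{for } R_f\lambda_k\leq t\leq R\lambda_k.
\]
The sequence $(\chi_k(f))_k$ defines a homomorphism $\chi$ from $G^+$ to the ultrapower of $\R$. Let $N$ be its kernel. The lifts of finitely many elements of $N$ fix $A_k(R\lambda_k)$ for large $R$ and almost all $k$, so $N$ is locally elliptic. If $\chi(f)\neq0$, then $f_k$ is hyperbolic for almost all $k$, by (a). Thus $N$ is the set of all elliptic elements of $G^+$. In particular, it is normal in $G$.

The group $G^+/N$ is finitely generated, abelian and torsion-free. By Armstrong's theorem \cite{A}, the fundamental group of the quotient of a simply connected complex is the quotient of the acting group by the subgroup generated by the elliptic elements. So $G^+/N=\pi_1(X/G^+)$. If this group contained $\Z^2$, we would have a $\pi_1$-injective map from a torus to some $Z_k/G^+$, which is homotopy equivalent to a graph. Hence $G^+/N$ is cyclic, and Lemma~\ref{lem:finite} applies.
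\end{proof}

\section{Tilted geodesics}
\label{sec:tilt}

From now on \emph{$X$ has connected links and is a union of essential $G$-c.s.} In particular, any two triangles are joined by a gallery, and any finite subcomplex lies in an essential $G$-c.s.

A \emph{direction} of a triangle $T$ is a unit vector in its plane. A \emph{vector} is a pair $(x,u)$, where $x$ is an interior point and $u$ is a direction of the same triangle. If distinct triangles $T,T'$ share an edge $e$, we can lay them out in the plane on the opposite sides of $e$. This takes each direction $u$ of $T$ to a direction $u'$ of $T'$, called its \emph{transport} across $e$.

\begin{defin}
Let $\theta>0$. A \emph{$\theta$-tilted geodesic} is a path traced by a nonempty finite sequence of the following moves on vectors.
\begin{itemize}
\item A \emph{tilt} goes from $(x,u)$ to $(x',u)$ inside one triangle, along a nontrivial segment $xx'$ making an angle $<\theta$ with $u$.
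\item A \emph{crossing} goes from $(x,u)$ in $T$ to $(x',u')$ in $T'$, for $T,T',u'$ as above, along a segment of direction $u$ in $T\cup T'$ through the interior of $e$.
\end{itemize}
\end{defin}

\begin{rem}
\label{rem:open}
Reversing a $\theta$-tilted geodesic and negating its directions gives a $\theta$-tilted geodesic. Each crossing can be rewritten as a tilt, a crossing and a tilt. It follows that, keeping the starting point, we can make any sufficiently small change to the endpoint and to the starting direction. The final direction then changes by the same angle.
\end{rem}

We also need one more move. A \emph{$\beta$-passage} through a vertex $v$ goes from $(x,u)$ to $(x',u')$ along segments $xv$ and $vx'$, each inside one triangle, with directions $u$ and $u'$. We require that $vx$ and $vx'$ are at distance $\geq\pi+\beta$ in the link of $v$. All three moves remain valid in a subcomplex containing them, and in its universal cover.

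\begin{lemma}
\label{lem:angle}
Let $Y$ be a $\CAT$ Euclidean complex with finitely many isometry types of simplices, and let $o\in Y$. For a vector $(x,u)$ with $x\neq o$, let $\alpha(x,u)$ be the angle between $u$ and the final direction of the geodesic $ox$. Let $\theta\leq\beta<\frac\pi4$ and suppose $\alpha(x,u)\leq\beta$.
\begin{enumerate}[(i)]
\item If there is a $\theta$-tilted geodesic of length $l$ from $(x,u)$ to $(x',u')$, then $\alpha(x',u')\leq\beta$ and $d(o,x')\geq d(o,x)+l\cos2\beta$.
\item If there is a $\beta$-passage from $(x,u)$ to $(x',u')$, then $\alpha(x',u')=0$ and $d(o,x')\geq d(o,x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) It suffices to consider one move, whose segment is a geodesic in $Y$. For $y$ on this segment in the interior of a triangle, let $\nabla_y$ be the final direction of $oy$. The derivative of $d(o,\cdot)$ along the segment is the cosine of the angle between $\nabla_y$ and the segment. Since $d(o,\cdot)$ is convex, this angle is nonincreasing. It is initially $\leq 2\beta$, which gives the distance estimate. For a crossing this angle is $\alpha$, and we are done.

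During a tilt, $\nabla_y$ varies continuously in one circle of directions. So it stays in the short arc between $\nabla_x$ and the direction of the segment. Both ends of this arc are at angle $\leq\beta$ from $u$.

(ii) We have $\angle_x(o,v)\geq\pi-\beta$, so $d(o,v)\geq d(o,x)$ and $\angle_v(o,x)\leq\beta$. Thus $vo$ and $vx'$ are at distance $\geq\pi$ in the link of $v$, and $ov\cdot vx'$ is a geodesic.
\end{proof}

Let $T_1,T_2,T_3$ be distinct triangles of $X$ containing an edge $e$, and let $p$ be an interior point of $e$. For a small $r>0$, let $pp_i$ be the segment of length $r$ in $T_i$ perpendicular to $e$, and let $u_i$ be its direction. Let $\theta<\frac\pi{12}$. A \emph{return} for $T_i$ consists of an element $g_i\in G$ and a path of one of the following two kinds:
\begin{itemize}
\item a $\theta$-tilted geodesic from $(p_i,u_i)$ to $g_i(p_i,-u_i)$, or
\item a concatenation of a $\theta$-tilted geodesic, a $3\theta$-passage, and a $\theta$-tilted geodesic, going from $(p_i,u)$ to $g_i(p_i,-u')$, where $u$ and $u'$ are at angle $<\theta$ from $u_i$.
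\end{itemize}

\begin{lemma}
\label{lem:pingpong}
If each $T_i$ has a return, then $G$ is not small.
\end{lemma}

\begin{proof}
Reversing the return for $T_i$ and translating it by $g_i^{-1}$ gives a return with element $g_i^{-1}$. For $i\neq j$ there is a crossing of length $2r$ from $(p_i,-u_i)$ to $(p_j,u_j)$. Consider a product $g=g_{i_1}^{\pm1}\cdots g_{i_n}^{\pm1}$ in which cyclically consecutive indices are distinct. Alternating translates of returns and of these crossings form a path $\gamma$ from $p_{i_1}$ to $gp_{i_1}$.

Suppose that $g$ fixes a vertex $z$. Join $z$ to $p_{i_1}$ by a piecewise linear path $\delta$. The loop $\delta\cdot\gamma\cdot(g\delta)^{-1}$ is contractible in some finite connected subcomplex $B$. Let $Y$ be the universal cover of $\bigcup_m g^mB$, which is $\CAT$ by Remark~\ref{rem:cat}. Lift $\gamma\cdot g\gamma\cdot g^2\gamma\cdots$ to $Y$. The endpoints of the lifts of all the $g^m\gamma$ are at distance $\leq|\delta|$ from a single lift of $z$.

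Let $o$ be the lift of $p$ in the triangle where the lifted path starts, so that $\alpha=0$ at the lift of $(p_{i_1},u_{i_1})$. By Lemma~\ref{lem:angle}, along a return the inequality $\alpha\leq2\theta$ passes from $(p_i,u_i)$ to $g_i^{\pm1}(p_i,-u_i)$, and $d(o,\cdot)$ does not decrease. Indeed, for a return of the second kind we have $\alpha\leq3\theta$ before the passage, $\alpha=0$ just after it, and $\alpha\leq\theta$ at the end. Each of the crossings between returns preserves $\alpha\leq2\theta$ and increases $d(o,\cdot)$ by at least $2r\cos4\theta$. So the distance from $o$ tends to infinity, which is a contradiction.

Thus no such $g$ is elliptic. Each nontrivial reduced word in $a=g_1g_2$ and $b=g_3ag_3^{-1}$ is conjugate to a product of this form. Hence $a,b$ generate a nonabelian free group acting freely.
\end{proof}

\section{Circulations}
\label{sec:circ}

We denote by bars the images in $X/G$. A \emph{hinge} is the image $(\bar e,\bar T,\bar T')$ of a triple consisting of an edge $e$ and two distinct triangles $T,T'$ containing it. We allow $\bar T=\bar T'$. A hinge can be lifted starting with any lift of $\bar T$. Transport across a hinge is well defined, and for $\bar T=\bar T'$ it is the reflection in $\bar e$.

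\begin{defin}
A \emph{circulation} is a finitely supported function $w\geq0$ on hinges such that $w(\bar e,\bar T,\bar T')=w(\bar e,\bar T',\bar T)$, and the sum
\[
w(\bar T)=\sum_{\bar T'}w(\bar e,\bar T,\bar T')
\]
is the same for the three edges $\bar e$ of $\bar T$. Hinges and triangles with $w>0$ are \emph{supported}. They form a finite graph, and $w$ is \emph{connected} if this graph is connected. The \emph{holonomy} of a connected circulation is the group of isometries of the circle of directions of a supported triangle given by the transports along closed paths in this graph.
\end{defin}

A sum of circulations is a circulation, and so is the restriction of a circulation to a component of its graph.

\begin{constr}
\label{con:w}
Let $H<G$, and let $Z$ be an essential $H$-c.s. We first define a circulation on $X/H$. At an edge lying in $n\geq2$ triangles of $Z/H$, give weight $\frac1{n-1}$ to each hinge formed by two distinct ones. At an edge lying in a single triangle of $Z/H$, give weight $1$ to the hinge from that triangle to itself, which exists since $Z$ is essential. Each triangle of $Z/H$ then has weight $1$. Summing over the fibres of $X/H\to X/G$ gives a circulation $w_Z$ on $X/G$.
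\end{constr}

The proof of the next lemma is a form of Poincar\'e recurrence for the Liouville measure (cf.\ \cite[\S3]{BB}). The tilts upgrade recurrence to transitivity.

\begin{lemma}
\label{lem:reach}
Let $w$ be a connected circulation, let $(p_0,u_0)$ be a vector in a lift of a supported triangle, and let $\theta>0$. Let $\bar T$ be a supported triangle.
\begin{enumerate}[(i)]
\item Suppose that the holonomy is finite. Let $u$ be a direction of $\bar T$ obtained from $u_0$ by transports across supported hinges, with the direction never parallel to the edge of the hinge. Then for each interior point $x$ of $\bar T$ there is a $\theta$-tilted geodesic from $(p_0,u_0)$ to a lift of $(x,u)$.
\item Suppose that the holonomy is infinite. Then for almost every direction $u$ of $\bar T$, and each interior point $x$ of $\bar T$, there is a $\theta$-tilted geodesic from some $(p_0,u_0')$ to a lift of $(x,u)$, with $u_0'$ at angle $<\theta$ from $u_0$.
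\end{enumerate}
\end{lemma}

\begin{proof}
We define a finite measure $m$ on the disjoint union of the circles of directions of the supported triangles. In case (i), it is the counting measure on the set of all iterated transports of $u_0$ across supported hinges. In case (ii), it is the arc length. In both cases, transport across a supported hinge preserves $m$.

Let $\mathcal A$ be the image in $X/G$ of the set of final vectors of the $\theta$-tilted geodesics starting as in the statement. It is closed under tilts and under crossings of hinges. By Remark~\ref{rem:open}, for each $u$ the set $\{x\colon(x,u)\in\mathcal A\}$ is open, and in case (ii) the set $\mathcal A$ is open.

For a direction $u$ of a supported triangle, a \emph{chord} is a nonempty intersection of the interior of that triangle with a line of direction $u$. The chords form an open interval, with the measure $|\cdot|$ given by the transverse width. Let $E(u)$ be the set of chords containing some point $x$ with $(x,u)\in\mathcal A$. Let $F(u)\subset E(u)$ be the set of chords all of whose points have this property. Let $E_{\bar e}(u)$ consist of the chords in $E(u)$ ending in the interior of $\bar e$, and let $F_{\bar e}(u)$ consist of the chords in $F(u)$ starting there.

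Let $u'$ be the transport of $u$ across a hinge with edge $\bar e$. Prolonging chords across that hinge preserves the width and maps $E_{\bar e}(u)$ into $F_{\bar e}(u')$. Below, $\int_{\bar S}$ denotes the integral with respect to $m$ over the directions of a triangle $\bar S$. By the definition of a circulation,
\begin{align*}
\sum_{\bar S}w(\bar S)\int_{\bar S}|E(u)|
&=\sum_{(\bar e,\bar S,\bar S')}w(\bar e,\bar S,\bar S')\int_{\bar S}|E_{\bar e}(u)|\\
&\leq\sum_{(\bar e,\bar S,\bar S')}w(\bar e,\bar S,\bar S')\int_{\bar S'}|F_{\bar e}(u')|
=\sum_{\bar S'}w(\bar S')\int_{\bar S'}|F(u')|.
\end{align*}
These sums are finite, and $F\subset E$, so we have equality throughout. Hence, for $m$-almost every $u$ and each supported hinge,
\begin{equation}
\label{eq:flux}
|E(u)|=|F(u)|\qquad\text{and}\qquad|E_{\bar e}(u)|=|F_{\bar e}(u')|.
\end{equation}

Fix such $u$. The set $E(u)$ is open, so $F(u)$ is dense in it. Let $c$ be a chord in the closure of $E(u)$, let $x\in c$, and pick $x'\in c$ behind $x$. There are points arbitrarily near $x'$ on the chords of $F(u)$, and from them $x$ is reached by a tilt. Thus $c\in F(u)$, and in particular $E(u)$ is closed. Consequently, either $E(u)$ is empty, or $(x,u)\in\mathcal A$ for all $x$. In the latter case we call $u$ \emph{reached}.

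Consider a supported hinge and a direction $u$ not parallel to its edge. After possibly reversing the hinge, $u$ points out of its triangle through that edge. By the second equality in \eqref{eq:flux}, outside a set of $m$-measure zero, $u$ is reached if and only if $u'$ is reached. In case (i) there are no exceptions and $u_0$ is reached, so we are done. In case (ii), almost all the directions near $u_0$ are reached, and the set of reached directions is invariant under the holonomy, up to measure zero. An infinite subgroup of $O(2)$ contains a dense group of rotations, which acts ergodically on the circle. Since $w$ is connected, almost every direction of each supported triangle is reached.
\end{proof}

\section{Free}
\label{sec:free}

An edge of $X$ is \emph{branching} if it lies in at least three triangles. The goal of this section is the following.

\begin{prop}
\label{prop:free}
Let $T_1,T_2,T_3$ be distinct triangles containing an edge $e$. If some circulation supports all the hinges $(\bar e,\bar T_i,\bar T_j)$ with $i\neq j$, then $G$ is not small.
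\end{prop}

To deal with infinite holonomy we need a link of diameter $>\pi$. The next lemma is well known (cf.\ \cite[Lem~6.1]{BB}). We give a proof, since our links might have arbitrarily short edges and distances might not be attained. A \emph{node} of a link is a vertex of degree $\geq3$. A \emph{segment} is a locally injective path between nodes with no node in its interior.

\begin{lemma}
\label{lem:link}
A link $L$ of $X$ of diameter $\leq\pi$ is a circle of length $2\pi$, or is a union of segments that all have the same length $\frac\pi m$, with $m$ an integer.
\end{lemma}

\begin{proof}
In this proof all paths are locally injective. Each path lies in the link of an essential $G$-c.s., so it can be prolonged indefinitely. If $L$ has no nodes, then it is therefore a circle, necessarily of length $2\pi$. Note that two distinct paths with the same endpoints, of lengths $l,l'$ and with a common initial subpath of length $r$, satisfy
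\begin{equation}
\label{eq:girth}
l+l'-2r\geq2\pi.
\end{equation}

We claim that if a path $\sigma$ of length $\pi$ ends at a node $x$, then its starting point $\xi$ is a node. Otherwise, for some $r\in(0,\frac\pi2)$ there are only two paths of length $r$ starting at $\xi$. For a small $\delta<\frac r2$, prolong $\sigma$ by $\delta$ into the interiors of two distinct edges at $x$, reaching points $\eta_1,\eta_2$. There is a path $\rho_i$ from $\xi$ to $\eta_i$ of length $<\pi+\delta$. Apply \eqref{eq:girth} to $\rho_i$ and $\sigma\cdot x\eta_i$. We see that $\rho_i$ has length $\geq\pi-\delta$ and does not start in the direction of $\sigma$. So $\rho_1,\rho_2$ share an initial subpath of length $r$. Moreover, $\rho_i$ does not end with $x\eta_i$, since otherwise the remaining part of $\rho_i$ and $\sigma$ would violate \eqref{eq:girth}. Thus the $\rho_i\cdot\eta_ix$ are two distinct paths from $\xi$ to $x$ of length $<\pi+2\delta$. They violate \eqref{eq:girth}, which justifies the claim.

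By the claim, each edge lies in a segment of length $\leq\pi$. Suppose that a segment of length $t<\pi$ starts at a node $x$. By the claim, each path of length $\pi-t$ starting at $x$ in a different edge ends at a node. Since $x$ has degree $\geq3$, a second application shows that each path of length $t$ starting at $x$ ends at a node. Hence all the segments at $x$ have the same length. As $L$ is connected, this length does not depend on $x$, and by the claim it divides $\pi$.
\end{proof}

\begin{lemma}
\label{lem:holonomy}
If $X$ has a branching edge and all its links have diameter $\leq\pi$, then each connected circulation has finite holonomy.
\end{lemma}

\begin{proof}
Glue the triangles of $X$ together along the non-branching edges only. The resulting components are surfaces with nonempty boundary, called \emph{patches} as in \cite{OP}. If one triangle of a patch has supported image, then all of them do. Consider only such patches. They are complete, since there are finitely many supported triangles. By Lemma~\ref{lem:link}, they are flat at the interior vertices and have angles $\frac\pi m$ at the boundary vertices. Only finitely many $m$ occur. Let $q$ be their common multiple.

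The universal cover of a patch is complete and flat, with locally convex boundary. So it is isometric to a closed convex subset of the plane, and its boundary is connected or consists of two parallel lines. In both cases the angles between its boundary edges are multiples of $\frac\pi q$. Distinguish in each triangle the $2q$ directions whose angles with these edges are multiples of $\frac\pi q$. This choice is $G$-invariant, and it is preserved by the transports across all supported hinges. A subgroup of $O(2)$ preserving a nonempty finite set of directions is finite.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
We can assume that the circulation $w$ is connected. By Lemma~\ref{lem:pingpong}, it suffices to find, for some $\theta<\frac\pi{12}$, a return for each $T_i$.

Suppose that the holonomy is finite, and let $\{i,j,k\}=\{1,2,3\}$. Transporting $u_i$ across $e$ to $T_j$, then to $T_k$, and then back to $T_i$, we obtain $-u_j$, $u_k$, and $-u_i$. So Lemma~\ref{lem:reach}(i) gives a return of the first kind.

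Suppose now that the holonomy is infinite. By Lemma~\ref{lem:holonomy}, for some $\theta<\frac\pi{12}$ there are points $\xi,\xi'$ at distance $>\pi+5\theta$ in the link of a vertex $v$. We can assume that they point into the interiors of triangles. Choose an essential $G$-c.s.\ $Z$ containing galleries from $T_1$ to these two triangles. Replace $w$ by the component of $w+w_Z$ containing $\bar T_1$. Then the images of both triangles are supported, and the holonomy is still infinite.

By Lemma~\ref{lem:reach}(ii), we can find segments $vx,vx'$ in these triangles, at angle $<\theta$ from $\xi,\xi'$, and $h,h'\in G$ with the following property. There are $\theta$-tilted geodesics $\gamma,\gamma'$ starting at $p_i$ in directions at angle $<\theta$ from $u_i$, and ending at $hx,h'x'$ in the directions pointing to $hv,h'v$. Then $\gamma$, followed by $h(xv\cdot vx')$ and by the reverse of $hh'^{-1}\gamma'$, is a return of the second kind.
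\end{proof}

\section{Branched surfaces}
\label{sec:branched}

In this section we prove Proposition~\ref{prop:sheet}. Thus we assume in addition that \emph{$G$ is small}.

\begin{lemma}
\label{lem:trunk}
Let $e$ be a branching edge.
\begin{enumerate}[(i)]
\item $\Stab(e)$ fixes one triangle containing $e$, called the \emph{trunk} of $e$, and acts transitively on the other ones, called the \emph{branches} of $e$.
\item For each $H<G$, each essential $H$-c.s.\ containing $e$ contains the trunk of $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $\Stab(e)$ has one orbit, or at least three orbits, of triangles containing $e$. Choose three distinct such triangles, in distinct orbits in the latter case, and an essential $G$-c.s.\ $Z$ containing them. Then $w_Z$ contradicts Proposition~\ref{prop:free}. Suppose now that there are two orbits, both of size $\geq2$, and choose $Z$ containing them. Modify $w_Z$ at $\bar e$ by giving weight $\frac12$ to each of the four hinges. The result is again a circulation contradicting Proposition~\ref{prop:free}.

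(ii) Let $T_1$ be the trunk and let $T_2,T_3$ be two branches of $e$. If an essential $H$-c.s.\ $Z$ contains $e$ but not $T_1$, then $w_Z$ supports $(\bar e,\bar T_2,\bar T_3)$, since all the branches have the same image in $X/G$. Let $Z'$ be an essential $G$-c.s.\ containing $T_1$ and $T_2$. Then $w_Z+w_{Z'}$ contradicts Proposition~\ref{prop:free}.
\end{proof}

By Lemma~\ref{lem:trunk}, an essential $G$-c.s.\ contains all the triangles of $X$ at each of its edges, and so it equals $X$. Thus $G$ acts cocompactly, and $X$ is $\CAT$ by Remark~\ref{rem:cat}. It is unbounded, since its geodesics can be extended \cite[II.5.10]{BH}.

\begin{lemma}
\label{lem:spin}
There is no vertex $v$, element $s\in\Stab(v)$, and point $\xi$ in the link of $v$ such that the distance in the link between $\xi$ and $s^n\xi$ tends to infinity.
\end{lemma}

\begin{proof}
Otherwise, since the link is connected, this holds for all $\xi$. Choose $h\in G$ with $hv\neq v$, and let $\gamma$ be the geodesic from $v$ to $hv$. Replace $s$ by a power so that all the nontrivial elements of $\langle s\rangle$ and of $\langle hsh^{-1}\rangle$ move the directions of $\gamma$, at $v$ and $hv$ respectively, by at least $\pi$. Map the Bass--Serre tree of $\langle s\rangle*\langle hsh^{-1}\rangle$ equivariantly to $X$, sending the fundamental edge to $\gamma$. This map takes geodesics to geodesics. So a nonabelian free subgroup acting freely on the tree acts freely on $X$, which is a contradiction.
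\end{proof}

Let $K$ be the normal subgroup of $G$ generated by the stabilisers of all triangles. It contains the stabiliser of each branching edge, since that group fixes the trunk. A step of a gallery from $T$ to $T'$ across an edge $e$ is \emph{forward} if $e$ is not branching or $T'$ is the trunk of $e$. In that case $\Stab(T)\subset\Stab(T')$. A gallery is \emph{forward} if all its steps are.

\begin{lemma}
\label{lem:forward}
Suppose that $K<H<G$ and $H$ acts cocompactly on $X$. Then for any triangles $T,T'$ there is a forward gallery from $T$ to an $H$-translate of $T'$.
\end{lemma}

\begin{proof}
Fix $T'$, and let $Z$ be the union of the triangles $T$ for which such a gallery exists. It is an $H$-c.s. Let $e$ be an edge of $Z$. If $e$ is not branching, then both its triangles lie in $Z$. If $e$ is branching, then all its branches lie in $Z$, since they are in one $K$-orbit and the steps from them to the trunk are forward. Thus $Z$ is essential. By Lemma~\ref{lem:trunk}(ii) it contains the trunks as well, and so $Z=X$.
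\end{proof}

\begin{lemma}
\label{lem:surface}
The quotient $\Sigma=X/K$ is a noncompact simply connected surface, possibly with boundary, on which $G/K$ acts properly and cocompactly.
\end{lemma}

\begin{proof}
The image of a branching edge lies in exactly two triangles of $\Sigma$, and the image of any other edge lies in one or two. So the link in $\Sigma$ of the image of a vertex $v$ is a connected $1$-manifold. The group $\Stab(v)$ acts on it cocompactly. If it were not compact, it would be a line on which some $s\in\Stab(v)$ acts as a nontrivial translation. This contradicts Lemma~\ref{lem:spin}, since the projection between the links does not increase distances. Thus $\Sigma$ is a surface. It is simply connected by Armstrong's theorem \cite{A}. The action of $G/K$ is free on the set of triangles, hence proper.

If $X$ has no branching edges, then all steps are forward. So $K$ acts trivially and $\Sigma=X$ is noncompact. Suppose then, for contradiction, that $X$ has a branching edge and that $\Sigma$ is a sphere or a disc.

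Let $\Delta$ be the dual graph, embedded in the interior of $\Sigma$. Orient its edges dual to the images of branching edges from the branch to the trunk, and leave the other ones unoriented. A path in $\Delta$ is \emph{forward} if it respects these orientations. A \emph{circuit} is an embedded forward cycle containing an oriented edge. By Lemma~\ref{lem:forward} with $H=K$, each oriented edge lies on a circuit. Among the discs in $\Sigma$ bounded by circuits choose a minimal one $D$, with boundary circuit $c$.

\smallskip
\noindent\textbf{Claim.} \emph{$D$ is the cell dual to an interior vertex of $\Sigma$.}
\smallskip

Otherwise, $\Delta$ has an edge in the interior of $D$. We first find an embedded forward path $\rho$ with distinct endpoints $x,y\in c$ and with interior in the interior of $D$. If some edge in the interior of $D$ is oriented, take a circuit through it. By the minimality of $D$, this circuit meets $c$ in at least two points, so it contains such $\rho$. If no such edge is oriented, take a dual cell in $D$ sharing an edge with $c$. Its boundary is embedded, thanks to the colouring, and is distinct from $c$, so it contains such $\rho$.

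Now $\rho$, followed by the arc of $c$ from $y$ to $x$, is a forward cycle. If it contains no oriented edge, then $\rho^{-1}$ followed by the arc of $c$ from $x$ to $y$ is a circuit. In both cases we have a circuit bounding a smaller disc. This proves the Claim.

\smallskip

Let $v$ be a lift of the vertex in the Claim, and let $L$ be its link. Then $L/(K\cap\Stab(v))$ is a circle $C$, oriented by $c$. Pull back this orientation to $L$. Since $c$ is a circuit, $L$ has a vertex of degree $\geq3$, and each vertex of $L$ has exactly one outgoing edge. A connected graph with the latter property has at most one cycle, which is then directed. Such a cycle would be invariant under $\Stab(v)$ and would map onto $C$. It would thus equal $L$, which is impossible.

So $L$ is a tree. Following the outgoing edges, we obtain a geodesic ray winding around $C$. Some $s\in K\cap\Stab(v)$ maps its first edge to the edge one full turn later. Since $s$ preserves the orientation of $L$, it shifts the ray into itself. This contradicts Lemma~\ref{lem:spin}.
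\end{proof}

\begin{lemma}
\label{lem:K}
The group $K$ is locally elliptic.
\end{lemma}

\begin{proof}
Let $F<K$ be finitely generated. An essential $F$-c.s.\ would have compact image in $\Sigma$. By Lemma~\ref{lem:trunk}(ii), this image would contain all the triangles of $\Sigma$ at each of its edges. It would then equal $\Sigma$, contradicting Lemma~\ref{lem:surface}. So Proposition~\ref{prop:tree} applies, and $F/N(F)$ is trivial, $\Z$, or $D_\infty$.

Call an elliptic element $a\in K$ a \emph{reflection} if $ab$ is not elliptic for some elliptic $b\in K$. Then for each finitely generated $F$ with $a,b\in F<K$ we have $F/N(F)=D_\infty$, and the image of $a$ has order $2$. Hence the product of two reflections is elliptic exactly when they have the same image in $F/N(F)$ for all sufficiently large $F$. This is an equivalence relation on reflections.

Suppose that $a$ and $b$ fix triangles and $ab$ is not elliptic. Then $a,b$ are inequivalent reflections. By Lemma~\ref{lem:forward} with $H=G$, each triangle stabiliser contains a conjugate of $a$, which is again a reflection. Two reflections fixing a common edge are equivalent. Following a gallery from a triangle fixed by $a$ to a triangle fixed by $b$, we obtain that $a,b$ are equivalent, which is a contradiction.

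Thus if $F$ is generated by finitely many elements that fix triangles, then these generators and their pairwise products have finite order in $F/N(F)$. This forces $F/N(F)$ to be trivial, so $F$ is elliptic. Each finitely generated subgroup of $K$ lies in such $F$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sheet}]
A good compact $2$-orbifold is finitely covered by a surface (see \cite[\S2]{Sc}). So, by Lemma~\ref{lem:surface}, a finite index subgroup $Q<G/K$ acts freely on $\Sigma$. It is infinite, and it is the fundamental group of a compact surface. A nonabelian free subgroup of $Q$ would lift to a subgroup of $G$ acting freely on $X$. Thus $Q$, and hence $G/K$, is virtually $\Z$ or virtually $\Z^2$. Elliptic elements of $G$ fix points of $\Sigma$, so they have finite order in $G/K$. By Lemmas~\ref{lem:K} and~\ref{lem:finite}, the group $G$ has rank $1$ or $2$.
\end{proof}

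\end{document}
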